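\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Superlinear Lower Bounds for Fourier Circuits\\ with Few Unrestricted Constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We prove superlinear lower bounds for linear circuits that compute the discrete Fourier transform with constants of unrestricted magnitude. The circuit may choose any $k$ complex numbers, depending on the length $N$, and use each of them as often as it likes. It may also use all roots of unity and all algebraic numbers of bounded height. We show that such a circuit needs $\Omega(N(\log N)^{1/(k+1)})$ gates, where the implied constant is absolute. Nothing is assumed about depth, conditioning or the normalization of the transform. A similar bound holds for the Walsh--Hadamard transform.

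Morgenstern's 1973 bound and its extensions require the constants to be bounded on all but fewer than $N$ gates. They give nothing once a single large constant can be reused freely. Our bound is superlinear for all $k=o(\log\log N)$. The problem with no restriction at all on the constants remains open.

The main step replaces the $k$ unknown constants by algebraic numbers of small height, while changing the computed matrix only by a scalar factor and an error of small rank. For this we describe the Fourier matrix by eight sparse symmetries. Relative property (T) shows that this description tolerates errors of linear rank. Such errors correspond to zeros of linear multiplicity, and the arithmetic B\'ezout inequality turns high multiplicity into small height.

\section{Introduction}

A \emph{linear circuit} has $N$ input nodes and a sequence of gates. Each gate computes $\alpha u+\beta v$, where $u,v$ are earlier nodes and $\alpha,\beta\in\C$ are the \emph{labels} of its two incoming edges. Some nodes are designated as outputs, so the circuit computes a matrix. Its \emph{size} is the number of gates. We study the Fourier and Walsh--Hadamard matrices
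\[
 F_N:=\big(e^{2\pi i xy/N}\big)_{x,y\in\Z/N},\qquad
 H_N:=\big((-1)^{\langle x,y\rangle}\big)_{x,y\in\{0,1\}^d}\quad(N=2^d).
\]
Both have circuits of size $O(N\log N)$. Whether they need superlinear size is one of the oldest questions in algebraic complexity.

Morgenstern~\cite{Mor} proved that a circuit for $F_N$ whose labels have modulus at most $B\ge1$ has size $\Omega(N\log N/\log 2B)$. This is trivial as soon as one label has modulus $N^{\Omega(1)}$. We remove the bound on the modulus and instead limit the \emph{number of different} unrestricted constants.

Let $h(c)$ be the logarithmic Weil height of an algebraic number $c$. Zero and the roots of unity have height $0$, and a reduced fraction $p/q$ has height $\log\max(|p|,|q|)$. Call a circuit a \emph{$(k,b)$-circuit} if there are $\theta_1,\dots,\theta_k\in\C$ such that every label has the form
\[
 c\quad\text{or}\quad c\,\theta_i,\qquad\text{with $c$ algebraic and } h(c)\le b.
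\]
The factor $c$ may differ from edge to edge. The numbers $\theta_i$ are arbitrary and may occur on any number of edges. The Cooley--Tukey circuit is a $(0,0)$-circuit. Following Chazelle~\cite{Cha}, we also allow some \emph{help gates}, whose labels are exempt from the condition.

\begin{theorem}[Superlinear Size with Few Unrestricted Constants]\label{main}
Let $N\ge2$, $k\ge0$, $b\ge0$ and $\lambda\in\C\setminus\{0\}$. Every $(k,b)$-circuit with at most $10^{-10}N$ help gates that computes $\lambda F_N$ has size at least
\[
 10^{-13}\,N\left(\frac{\log N}{1+b}\right)^{1/(k+1)}.
\]
For $\lambda H_N$ the same bound holds with $\sqrt{\log N}$ in place of $\log N$.
\end{theorem}

\begin{remark}
The theorem has the following consequences.
\begin{enumerate}[(a)]
\item A circuit for $F_N$ that uses roots of unity and one further constant, however large, small or precise, has size $\Omega(N\sqrt{\log N})$.
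\item A circuit of size $O(N)$ for $F_N$ or $H_N$, if one exists, has $\Omega(\log\log N)$ distinct labels that are not roots of unity. For each fixed $b$, this remains true if we discard all labels of height at most $b$.
\item Since $\lambda$ is arbitrary, the bounds apply to the unitary and inverse transforms.
\end{enumerate}
\end{remark}

We know of no earlier superlinear bound in this model for any $k\ge1$. We do not prove a superlinear bound for all linear circuits: Theorem~\ref{main} is no longer superlinear when $k$ reaches the order of $\log\log N$. We have not tried to optimize the numerical constants.

\subsection{Motivation}

\paragraph{Unrestricted Constants Help.}
Bounding the labels is a real restriction on Fourier circuits. Alman~\cite{Alm} used unrestricted coefficients to beat the bounded-coefficient lower bounds for $H_N$ in small depth. Two recent preprints~\cite{OAIa,OAIb} do so for $F_N$ in unrestricted depth, the second with $O(N(\log N)^{1-10^{-13}})$ operations. It is therefore natural to ask how much large constants can save. Theorem~\ref{main} shows that boundedly many of them cannot bring the size down to $O(N)$.

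\paragraph{Reuse of a Large Constant.}
A help gate changes the computed matrix by rank at most one, which is why a limited number of them can be tolerated. A constant that occurs on $10N$ edges cannot be handled in this way. It can create a huge determinant, and it can hide data at a tiny scale and recover it later by cancellation. Our proof makes no attempt to follow these magnitudes through the circuit. It moves to a different choice of constants for the same graph.

\section{Related Work: Bounded Coefficients, Rigidity and Zero Estimates}

Chazelle~\cite{Cha} extended Morgenstern's determinant argument to help gates, using the interlacing of singular values. Raz~\cite{Raz} and B\"urgisser and Lotz~\cite{BL} proved bounded-coefficient lower bounds for matrix multiplication and for convolution, the latter with up to $(1-\varepsilon)N$ help gates. Ailon~\cite{Ail} proved a bound $\Omega(N\log N/\kappa)$ for in-place computations whose intermediate matrices have condition number at most $\kappa$. For arbitrary constants and logarithmic depth, the classical approach is Valiant's rigidity~\cite{Val}. However, neither $H_N$~\cite{AW} nor $F_N$~\cite{DL} is rigid enough for it. Our final counting step follows Morgenstern and Chazelle, but is carried out at all places of a number field.

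\paragraph{Expansion in the Rank Metric.}
Lubotzky and Zelmanov~\cite{LZ} obtained dimension expanders from property (T) by comparing rank with the Frobenius norm in the adjoint representation. We use their idea to prove a version of Schur's lemma in the rank metric. Our generators are of the Margulis type, as in the quantum expanders of Gross and Eisert~\cite{GE}. The spectral input is due to Burger~\cite{Bur} and Shalom~\cite{Sha}, and we use the constant of Kassabov~\cite{Kas}.

\paragraph{Multiplicity and Height.}
A component along which a system of equations vanishes to high order has small degree and small height. This principle underlies Philippon's zero estimates~\cite{Phi} and Faltings's product theorem~\cite{Fal}. We apply it to the rank loci of a circuit, using the height bound of Mart\'inez and Sombra~\cite{MS}.

\subsection{AI methodology}
The question, the proofs and the exposition in this paper were produced by an AI system. The proofs have not been formally verified.

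\section{Proof Overview}

\subsection{Notational Conventions}
Logarithms are natural. We write $\|\cdot\|_F$ for the Frobenius norm and $[X,g]=Xg-gX$. Put
\[
 \Gamma:=\log N\ \text{ in the Fourier case},\qquad \Gamma:=\sqrt{\log N}\ \text{ in the Hadamard case}.
\]

For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value of $\Q$, and let $n_v:=[K_v:\Q_v]/[K:\Q]$. The weights $n_v$ of the archimedean places sum to $1$. The product formula says that $\sum_v n_v\log|c|_v=0$ for $c\ne0$. The height of $\xi\in K^k$ is
\[
 h(\xi):=\sum_v n_v\log\max(1,|\xi_1|_v,\dots,|\xi_k|_v).
\]
For a polynomial $f$ over $K$, let $\|f\|_v$ be the sum of the $v$-absolute values of its coefficients if $v$ is archimedean, and their maximum otherwise. For $f\ne0$ put $\ell(f):=\sum_v n_v\log\|f\|_v$. Neither $h$ nor $\ell$ changes when $K$ is enlarged.

A \emph{symbolic circuit} is a $(k,b)$-circuit without help gates in which $\theta_1,\dots,\theta_k$ are replaced by variables $x_1,\dots,x_k$. It computes a matrix of polynomials. The next lemma is the only way in which circuit size enters our estimates.

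\begin{lemma}[Minors of a Circuit]\label{minors}
Consider a symbolic circuit with at most $T$ gates. There are numbers $B_v\ge1$ with
$\sum_v n_v\log B_v\le T(\log3+2b)$
such that every minor $f$ of its matrix has $\deg f\le T$ and $\|f\|_v\le B_v$ for all $v$.
\end{lemma}
\begin{proof}
A minor with a repeated output node is zero. By Lindstr\"om's lemma~\cite{Lin}, any other minor is a signed sum over families of vertex-disjoint paths from the chosen inputs to the chosen outputs. Each family contributes the product of its labels. A family is determined by its edge set, which contains at most one of the two edges entering each gate. So there are at most $3^T$ terms, each of degree at most $T$. Let $c_e$ be the algebraic factor of the label on edge $e$. Take $B_v=\prod_e\max(1,|c_e|_v)$, multiplied by $3^T$ if $v$ is archimedean.
\end{proof}

\subsection{Replacing the Constants}
Let $A$ be the two-dimensional transform, a matrix of order $n=N^2$. Suppose that a symbolic circuit of size $O(Ln)$ computes $M(x)$, and that $M(\theta)$ is a nonzero multiple of $A$. In this sketch take $b=O(1)$.

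\paragraph{Constants of small height.}
At the primes dividing $N$, the singular values of $A$ are far from equal. This survives rescaling and perturbations of small linear rank. With the product formula it gives $\Gamma=O(L(1+h(\theta)))$ whenever $\theta$ is algebraic. We have no bound on $h(\theta)$, so we look for another point $\xi$ to use in its place.

\paragraph{Limitation of the obvious equations.}
The entries of $M(x)$ can have degree about $Ln$. Elimination applied to the equations $M(x)=\lambda A$ therefore gives height bounds that are polynomial in $n$. We need a bound that is $o(\log n)$.

\paragraph{Rank gives multiplicity.}
Suppose that $k=1$ and that the rank of a matrix $\Phi(x)$ drops by $R$ at $x=\theta$. Then $\theta$ is a root of multiplicity at least $R$ of some nonzero minor $f$, so $h(\theta)\le\ell(f)/R$. If $\Phi$ has a symbolic circuit of size $O(Ln)$ and $R=\Omega(n)$, then $h(\theta)=O(L)$. If there is no such drop, a suitable root of unity is almost as good as $\theta$. Theorem~\ref{special} extends this dichotomy to $k$ variables, with height $O(L)^k$.

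\paragraph{A rank test from symmetries.}
We cannot take $\Phi=M-\lambda A$. The scalar $\lambda$ is unrestricted, and the minors of $A$ alone can contribute $n\log n$ to $\ell(f)$. Instead we use eight monomial matrices $g$ for which $\hat g=AgA^{-1}$ is also monomial, and we stack the matrices $Mg-\hat gM$. This test costs $O(Ln)$ gates and does not involve $\lambda$. We begin by showing that it is sound.

\section{A Rank Test for the Fourier Matrix}

In the Fourier case let $\cR=\Z/N$, $\psi(a)=e^{2\pi ia/N}$ and $\tau=1$. In the Hadamard case let $\cR=\mathbb F_{2^d}$ and $\psi(a)=(-1)^{\mathrm{Tr}(a)}$, and let $\tau$ generate the field. In both cases $t\mapsto\tau$ maps $\Z[t]$ onto $\cR$. The matrix $F:=(\psi(xy))_{x,y\in\cR}$ is $F_N$ or $H_N$, up to the order of its rows and columns. Put
\[
 A:=F\otimes F=\big(\psi(\langle x,y\rangle)\big)_{x,y\in\cR^2},\qquad n:=N^2.
\]
For $a\in\cR^2$ and $U\in\mathrm{SL}_2(\cR)$, define unitary matrices by
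\[
 T_ae_y=e_{y+a},\qquad D_ae_y=\psi(\langle a,y\rangle)e_y,\qquad P_Ue_y=e_{Uy}.
\]
Direct calculation gives
\begin{equation}\label{sym}
 AT_a=D_aA,\qquad AD_a=T_{-a}A,\qquad AP_U=P_{U^{-\top}}A.
\end{equation}
Let $\cG$ be the following list of eight matrices: $T_a$ and $D_a$ for $a=(1,0),(0,1)$, and $P_U$ for the four elementary matrices $U$ with off-diagonal entry $1$ or $\tau$. For $g\in\cG$ put $\hat g:=AgA^{-1}$. By \eqref{sym}, both $g$ and $\hat g$ are monomial matrices whose nonzero entries are roots of unity.

We use the following result. Here $\mathrm{EL}_2$ is the group generated by the elementary $2\times2$ matrices.

\begin{theorem}[Relative Property (T)~{\cite[\S2]{Kas}}]\label{T}
Let $\Sigma\subset \mathrm{EL}_2(\Z[t])\ltimes\Z[t]^2$ consist of the elementary matrices with off-diagonal entry $\pm1$ or $\pm t$, the two standard basis vectors, and their negatives. Suppose that a unitary representation of this group has a unit vector that every element of $\Sigma$ moves by at most $1/15$. Then it has a nonzero $\Z[t]^2$-invariant vector.
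\end{theorem}

\begin{lemma}[Spectral Gap]\label{gap}
Every complex $n\times n$ matrix $Y$ satisfies
\[
 \Big\|Y-\frac{\tr Y}{n}I\Big\|_F^2\le450\max_{g\in\cG}\|[Y,g]\|_F^2 .
\]
\end{lemma}
\begin{proof}
The maps $(U,a)\mapsto T_aP_U$ and $(U,a)\mapsto D_aP_{U^{-\top}}$ are unitary representations of the group in Theorem~\ref{T}. Both send $\Sigma$ to members of $\cG$ and their inverses. Let each act on matrices by conjugation, and let $\Pi_1,\Pi_2$ be the orthogonal projections onto the respective $\Z[t]^2$-invariant matrices.

Since $\Z[t]^2$ is normal, $\ker\Pi_i$ is a subrepresentation, and it has no nonzero $\Z[t]^2$-invariant vector. Theorem~\ref{T} gives $\|Y-\Pi_iY\|_F\le15\max_g\|[Y,g]\|_F$. The projection $\Pi_2$ keeps the diagonal of a matrix, and $\Pi_1$ averages over translations. Hence $\Pi_1\Pi_2Y=(\tr Y/n)I$. Finally,
$\|Y-\Pi_1\Pi_2Y\|_F^2=\|Y-\Pi_1Y\|_F^2+\|\Pi_1(Y-\Pi_2Y)\|_F^2$.
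\end{proof}

The matrices that we test may have enormous norm. We therefore apply Lemma~\ref{gap} to bounded functions of them, after choosing a suitable center and scale. Write $\sigma_1\ge\sigma_2\ge\cdots$ for singular values.

\begin{theorem}[Schur's Lemma in the Rank Metric]\label{schur}
Let $X$ be a complex $n\times n$ matrix and let $\rho:=\max_{g\in\cG}\rk[X,g]$. If $10^6\rho\le n/2$, then $\rk(X-zI)\le10^6\rho$ for some $z\in\C$.
\end{theorem}
\begin{proof}
\textbf{Center and scale.} Put $q:=10^6\rho$. The function $z\mapsto\sigma_{q+1}(X-zI)$ is continuous and tends to infinity with $|z|$. Let $z$ attain its minimum $\sigma$. We must show that $\sigma=0$. Suppose not, and define
\[
 Y:=(X-zI)/\sigma,\qquad Q:=(I+Y^*Y)^{-1},\qquad Z:=YQ.
\]
Then $0\preceq Q\preceq I$ and $\|Z\|\le1/2$. Put $\alpha:=\tr Q/n$ and $\beta:=\tr Z/n$. At least $n-q\ge n/2$ singular values of $Y$ are at most $1$. So $\alpha\ge1/4$ and $|\beta/\alpha|\le2$.

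\textbf{$Q$ and $Z$ are nearly scalar.} Conjugation by $g\in\cG$ changes $Y$ by rank at most $\rho$. The same holds for $Y^*$, because $g$ is unitary. It therefore changes $Q$ by rank at most $2\rho$ and $Z$ by rank at most $3\rho$. Both changes have operator norm at most $1$. Lemma~\ref{gap} gives
\[
 \|Q-\alpha I\|_F^2+\|Z-\beta I\|_F^2\le2250\rho.
\]
Together these two matrices have at most $400\cdot2250\rho\le q$ singular values above $1/20$. Hence there is a subspace $W$ of codimension at most $q$ on which both have norm at most $1/20$.

\textbf{A better center.} For $w\in W$ we have $\|Qw\|\ge(1/4-1/20)\|w\|=\|w\|/5$. Thus
\[
 \Big\|\Big(Y-\frac\beta\alpha I\Big)Qw\Big\|
 =\Big\|(Z-\beta I)w-\frac\beta\alpha(Q-\alpha I)w\Big\|
 \le\frac3{20}\|w\|\le\frac34\|Qw\|.
\]
The subspace $QW$ has codimension at most $q$, so $\sigma_{q+1}(Y-(\beta/\alpha)I)\le3/4$. Then $z+\sigma\beta/\alpha$ contradicts the choice of $z$.
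\end{proof}

\section{Minors of Matrices Close to the Fourier Matrix}

Let $M$ be an $n\times n$ matrix over a number field. At an archimedean place $v$, let $\sigma_{1,v}(M)\ge\dots\ge\sigma_{n,v}(M)$ be the usual singular values. At a finite place, let them be the absolute values of the diagonal entries of the Smith normal form over the valuation ring. Let $m_{j,v}(M)$ be the largest $v$-absolute value of a $j\times j$ minor. We use two standard facts.
\begin{enumerate}[(i)]
\item The product $\sigma_{1,v}\cdots\sigma_{j,v}$ is the operator norm of the $j$th exterior power. It equals $m_{j,v}$ at a finite place, and lies between $m_{j,v}$ and $2^nm_{j,v}$ at an archimedean place.
\item The number $\sigma_{i,v}$ is the distance, in operator norm, to the matrices of rank less than $i$. So $\sigma_{i+\rho,v}(M+E)\le\sigma_{i,v}(M)$ whenever $\rk E\le\rho$.
\end{enumerate}

\begin{lemma}[Spread at the Finite Places]\label{spread}
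Let $N\ge2^{16}$, and work over a number field containing the entries of $A$. For each finite place $v$ there are $a_v^+\ge a_v^->0$ such that at least $n/64$ of the values $\sigma_{i,v}(A)$ are at least $a_v^+$, at least $n/64$ of them are at most $a_v^-$, and
\[
 \sum_{v\text{ finite}}n_v\log(a_v^+/a_v^-)\ge\Gamma/5 .
\]
\end{lemma}
\begin{proof}
\textbf{Fourier case.} Let $\zeta=e^{2\pi i/N}$ and $\delta_j:=\prod_{l=1}^j(1-\zeta^l)$. The Gaussian binomial coefficients $\binom xj_\zeta$ lie in $\Z[\zeta]$ and satisfy the classical identity $z^x=\sum_j\binom xj_\zeta\prod_{l=0}^{j-1}(z-\zeta^l)$; see~\cite{GR}. At $z=\zeta^y$ it reads
\[
 \zeta^{xy}=\sum_{j=0}^{N-1}\binom xj_{\!\zeta}\,(-1)^j\zeta^{j(j-1)/2}\,\delta_j\,\binom yj_{\!\zeta}\qquad(0\le x,y<N).
\]
The matrix of Gaussian binomials is unitriangular. So the singular values of $F$ at a finite place are $|\delta_0|_v\ge\dots\ge|\delta_{N-1}|_v$, and those of $A$ are their pairwise products. Put
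\[
 m:=\lfloor N/8\rfloor,\qquad a_v^+:=|\delta_m|_v^2,\qquad a_v^-:=|\delta_{N-1-m}|_v^2 .
\]
Each of the two counts in the statement is at least $(m+1)^2\ge n/64$.

Write $w(c):=-\sum_{v\text{ finite}}n_v\log|c|_v$, and let $\omega\ne1$ be a root of unity. Evaluating the cyclotomic polynomial at $1$ shows that $w(1-\omega)=(\log p)/\varphi(p^e)$ if $\omega$ has prime power order $p^e$, and $w(1-\omega)=0$ otherwise. If $\zeta^l$ has order $p^e$, then $N/p^e$ divides $l$. There are at most $p^e/8\le\varphi(p^e)/4$ such $l$ in $[1,m]$. Therefore
\[
 w(\delta_m)\le\frac14\sum_{p^e\mid N,\ e\ge1}\log p=\frac14\log N.
\]
Also $\delta_m\delta_{N-1-m}$ is a unit times $\delta_{N-1}=N$. The sum in the statement is therefore $2(\log N-2w(\delta_m))\ge\log N$.

\textbf{Hadamard case.} Over $\Z$, the matrix $H_2$ is equivalent to $\mathrm{diag}(1,2)$. So the singular values of $A$ are $|2|_v^{|y|}$ for $y\in\{0,1\}^{2d}$, where $|y|$ is the Hamming weight. Each weight has probability at most $d^{-1/2}$. As $d\ge16$, at most $\sqrt d/4+1\le\sqrt d/2$ integers lie within $\sqrt d/8$ of $d$. By symmetry, each of the two remaining tails has probability at least $1/4$. Take $a_v^\pm:=|2|_v^{\,d\mp\sqrt d/8}$. The sum is $(\sqrt d\log2)/4\ge\sqrt{\log N}/5$.
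\end{proof}

\begin{proposition}[Minors of Large Height]\label{large}
Let $N\ge2^{16}$. Let $M=zA+E$, where $z\ne0$ and the entries of $E$ are algebraic, and $\rk E\le n/256$. Then for some $j\le\rk M$,
\[
 \sum_v n_v\log m_{j,v}(M)\ \ge\ \frac{n\Gamma}{2560}-n\log2 .
\]
\end{proposition}
\begin{proof}
Put $\rho:=\rk E$ and $j:=\lfloor(n-\rho)/2\rfloor$, so that $\rk M\ge2j$. For $l\le2j$ define
\[
 \eta(l):=\sum_v n_v\sum_{i\le l}\log\sigma_{i,v}(M).
\]
Apply the product formula to a nonzero minor of order $2j$. By (i), this gives $\eta(2j)\ge0$. Hence
\[
 2\eta(j)\ \ge\ 2\eta(j)-\eta(2j)\ =\ \sum_v n_v\sum_{i\le j}\log\frac{\sigma_{i,v}(M)}{\sigma_{2j+1-i,v}(M)} .
\]
Every term on the right is nonnegative.

Let $u:=\lceil n/64\rceil$ and $1\le i\le u-2\rho-1$. Then $i\le j$, $i+\rho\le u$ and $2j+1-i-\rho\ge n-u+1$. By (ii) and Lemma~\ref{spread}, at every finite place,
\[
 \sigma_{i,v}(M)\ge|z|_v\,a_v^+,\qquad \sigma_{2j+1-i,v}(M)\le|z|_v\,a_v^- .
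\]
There are at least $n/128-1\ge n/256$ such indices $i$. The factor $|z|_v$ cancels in the ratio, so $2\eta(j)\ge(n/256)(\Gamma/5)$. Now apply (i) again.
\end{proof}

\section{The Circuit Lower Bound}

The remaining ingredient is a statement about arbitrary symbolic circuits. We prove it in Section~\ref{sec:special}.

\begin{theorem}[Specialization to Small Height]\label{special}
Let a symbolic circuit with at most $T$ gates compute a matrix $\Phi(x)$ that has at most $T$ rows and columns in total. Let $\theta\in(\C^\times)^k$, let $p$ be a polynomial with $p(\theta)\ne0$, and let $R$ be an integer with $1\le R\le T$. Then there is a point $\xi\in(\C^\times)^k$ with algebraic coordinates such that
\[
 p(\xi)\ne0,\qquad \rk\Phi(\xi)\le\rk\Phi(\theta)+R-1,\qquad h(\xi)\le(1+b)\,(6T/R)^k .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let the circuit have size $LN$, and put $\varepsilon:=10^{-10}$. The rows of $\lambda F$ are distinct, and each has at least two nonzero entries. So the outputs are $N$ distinct gates and $L\ge1$. This proves the theorem for $N<2^{16}$, and we assume $N\ge2^{16}$.

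\textbf{Removing the help gates.} Set both labels of every help gate to zero. The old and new circuits agree on all inputs for which every help gate of the old circuit evaluates to zero. So the matrix changes by rank at most $\varepsilon N$. We may assume that each $\theta_i$ is nonzero, since $0$ is a permitted label. Replacing $\theta$ by $x$ gives a symbolic circuit whose matrix $M_1(x)$ satisfies $\rk(M_1(\theta)-\lambda F)\le\varepsilon N$.

\textbf{Passing to two dimensions.} Apply this circuit to the rows and then to the columns of an $N\times N$ array. This computes $M(x):=M_1(x)\otimes M_1(x)$ with $S:=2Ln$ gates and the same $k$ variables. We have
\begin{equation}\label{close}
 \rk\big(M(\theta)-\lambda^2A\big)\le2\varepsilon n .
\end{equation}
In particular, some minor $p$ of $M$ of order greater than $n/2$ has $p(\theta)\ne0$.

\textbf{The test circuit.} Let $\Phi(x)$ be the $8n\times n$ matrix obtained by stacking $M(x)g-\hat gM(x)$ for $g\in\cG$. Each block needs two copies of the circuit for $M$ and $2n$ further gates, whose labels are zero or roots of unity. So $\Phi$ has a symbolic circuit with at most $T:=24S$ gates, and $9n\le T$. Since $Ag=\hat gA$, inequality \eqref{close} gives $\rk\Phi(\theta)\le32\varepsilon n$.

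\textbf{New constants.} Apply Theorem~\ref{special} with $R:=\lceil\varepsilon n\rceil$. We get an algebraic point $\xi$ with
\[
 \rk M(\xi)>n/2,\qquad \rk\Phi(\xi)\le33\varepsilon n,\qquad h(\xi)\le(1+b)(288L/\varepsilon)^k .
\]
Put $X:=A^{-1}M(\xi)$. For $g\in\cG$ we have $A[X,g]=M(\xi)g-\hat gM(\xi)$, so $\rk[X,g]\le33\varepsilon n$. By Theorem~\ref{schur},
\[
 M(\xi)=zA+E,\qquad \rk E\le33\cdot10^6\,\varepsilon n\le n/256 .
\]
The number $z$ is an eigenvalue of $X$, so it is algebraic. It is nonzero because $\rk M(\xi)>n/2$.

\textbf{Comparing heights.} By Lemma~\ref{minors}, every minor of $M(\xi)$ has $v$-absolute value at most $B_v\max(1,|\xi_1|_v,\dots,|\xi_k|_v)^S$. Proposition~\ref{large} therefore gives
\[
 \frac{n\Gamma}{2560}\ \le\ n\log2+2S(1+b)+S\,h(\xi)\ \le\ 4S(1+b)(288L/\varepsilon)^k .
\]
Substituting $S=2Ln$, we obtain
\[
 \frac{\Gamma}{1+b}\ \le\ 20480\,L\,(288L/\varepsilon)^k\ \le\ (288L/\varepsilon)^{k+1}.
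\]
The theorem follows because $\varepsilon/288>10^{-13}$.
\end{proof}

\section{Specialization to Small Height via Multiplicity}\label{sec:special}

We use the following form of the arithmetic B\'ezout inequality. It is the bound displayed after Theorem~1.1 of~\cite{MS}, taken for the Weil height on projective space and restricted to one point of the zero cycle.

\begin{theorem}[Height of an Isolated Zero~\cite{MS}]\label{bezout}
Let $f_1,\dots,f_m$ be polynomials in $m\ge1$ variables with algebraic coefficients and degrees at most $T$. Let $\xi\in(\C^\times)^m$ be an isolated common zero. Let $\mu$ be its multiplicity, that is, the dimension of the local ring at $\xi$ modulo $(f_1,\dots,f_m)$. Then $\xi$ is algebraic and
\[
 \mu\, h(\xi)\le T^{m-1}\sum_{i=1}^m\ell(f_i).
\]
\end{theorem}

If each $f_i$ vanishes to order at least $\mu_i$ at $\xi$, then $\mu\ge\mu_1\cdots\mu_m$~\cite[Corollary~12.4]{Ful}. We also use the fact that the vectors whose coordinates are roots of unity are Zariski dense in affine space. This lets us make generic choices at no cost in height.

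\begin{proof}[Proof of Theorem~\ref{special}]
The case $k=0$ is trivial, so let $k\ge1$. All varieties below lie in $(\C^\times)^k$. Put $r:=\rk\Phi(\theta)$, and for $0\le j<R$ let
\[
 Z_j:=\{x:\rk\Phi(x)\le r+j\}.
\]
Then $\theta\in Z_0\subseteq\dots\subseteq Z_{R-1}$. Let $m_j$ be the least codimension of an irreducible component of $Z_j$ through $\theta$, so that $k\ge m_0\ge\dots\ge m_{R-1}\ge0$. For $1\le i\le m_0$, let $j_i$ be the largest $j$ with $m_j\ge i$. Thus $i\le m_j$ if and only if $j\le j_i$.

\textbf{Choosing a rank level.} Summing over all levels gives
\[
 \sum_{j=0}^{R-1}\sum_{i=1}^{m_j}\log\frac{R}{j_i-j+1}
 =\sum_{i=1}^{m_0}\sum_{l=1}^{j_i+1}\log\frac Rl
 \le k\log\frac{R^R}{R!}\le kR .
\]
Fix a level $j$ whose inner sum is at most $k$. Put $m:=m_j$, and put $\mu_i:=j_i-j+1\ge1$ for $i\le m$. Then
\begin{equation}\label{mult}
 \mu_1\cdots\mu_m\ge e^{-k}R^m .
\end{equation}
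Let $V$ be a component of $Z_j$ through $\theta$ of codimension $m$. Every point of $V$ satisfies the required rank bound. If $m=0$, take for $\xi$ any vector of roots of unity with $p(\xi)\ne0$. From now on assume $m\ge1$.

\textbf{Equations for $V$.} We construct $f_1,\dots,f_m$, where $f_i$ is a linear combination of the minors of $\Phi$ of order $r+j_i+1$, with roots of unity as coefficients. Any such combination vanishes on $V$. We maintain the property that every component of $\{f_1=\dots=f_i=0\}$ containing $V$ has codimension at least $i$. This holds for $i=0$.

Given $f_1,\dots,f_{i-1}$, let $W$ be a component of their zero set that contains $V$ and has codimension exactly $i-1$. It passes through $\theta$, and $m_{j_i}\ge i$, so $W\not\subseteq Z_{j_i}$. Hence some minor of order $r+j_i+1$ does not vanish on $W$. The coefficient vectors whose combination vanishes on $W$ therefore form a proper linear subspace. There are finitely many such $W$, so some vector of roots of unity avoids all these subspaces. It defines $f_i$, and the property is preserved. At the end, $V$ is a component of $\{f_1=\dots=f_m=0\}$.

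\textbf{The equations vanish to high order.} Let $y\in V$. A square submatrix of $\Phi$ of order $r+j_i+1$ has corank at least $\mu_i$ at $y$. After invertible row operations with constant coefficients, $\mu_i$ of its rows vanish at $y$. So its determinant vanishes to order at least $\mu_i$ at $y$. The same then holds for $f_i$.

\textbf{Slicing down to a point.} After renumbering the variables, the projection $\pi$ of $V$ to the last $k-m$ coordinates is dominant. Choose a dense open set $V^\circ\subseteq V$ on which $p$ does not vanish, which meets no other component of $\{f_1=\dots=f_m=0\}$, and on which $\pi$ has finite fibers. This is possible because $V$ is irreducible of dimension $k-m$ and $p(\theta)\ne0$.

The image $\pi(V^\circ)$ contains a nonempty Zariski open set, and hence a vector $\omega$ of roots of unity. Choose $\xi=(\xi',\omega)\in V^\circ$. If $m=k$, then $\omega$ is empty and $\xi=\theta$. The point $\xi'$ is an isolated common zero of the polynomials $\tilde f_i:=f_i(\cdot,\omega)$ in $m$ variables. In particular, none of them is the zero polynomial. Each $\tilde f_i$ vanishes to order at least $\mu_i$ at $\xi'$.

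\textbf{The height bound.} The matrix $\Phi$ has at most $2^T$ minors, and substituting roots of unity does not increase any $\|\cdot\|_v$. Lemma~\ref{minors} gives
\[
 \deg\tilde f_i\le T,\qquad \ell(\tilde f_i)\le T(\log6+2b)\le2T(1+b).
\]
By Theorem~\ref{bezout} and \eqref{mult}, the point $\xi$ is algebraic and
\[
 h(\xi)=h(\xi')\le\frac{2m(1+b)\,T^m}{e^{-k}R^m}\le2k\,e^k(1+b)(T/R)^k\le(1+b)(6T/R)^k .
\]
The last step uses $2k\le2^k$ and $2e<6$.
\end{proof}

\end{document}
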